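\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\ch}{ch}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ob}{\mathfrak o}
\newcommand{\dbar}{\bar\partial}

\title{Symplectic structures up to stable diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed oriented manifold of dimension $2n\geq 6$ is stably diffeomorphic to a symplectic manifold if and only if it is stably complex and has a degree two class with positive top power. The symplectic manifold can be taken of general type. In the simply connected case, the manifold itself becomes symplectic after connected sum with copies of $S^n\times S^n$.
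\end{abstract}

\section{Introduction}

This paper determines which closed manifolds of dimension $2n\geq 6$ are symplectic, once one agrees to ignore connected summands $S^n\times S^n$. Two closed oriented manifolds $M$ and $X$ are called \emph{stably diffeomorphic} if there is an orientation preserving diffeomorphism $M\#r(S^n\times S^n)\cong X\#s(S^n\times S^n)$ for some $r,s\geq 0$.

A closed symplectic manifold whose first Chern class is a multiple of $[\omega]$ is said to be of general type, Calabi-Yau or Fano when the multiple is negative, zero or positive. Della Vedova and Gatti \cite{DVG} obtain many such manifolds as compact quotients of adjoint orbits, and these often lack the homotopy type of a K\"ahler manifold. Being locally homogeneous, their examples still have very special topology, and this raises some questions. Does the general type condition restrict the topology of a manifold? Does the mere existence of a symplectic form? Are there hidden constraints on the cohomology ring, or inequalities for the Pontryagin classes?

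Thurston \cite{Thurston} conjectured that an almost complex structure and a class $a\in H^2$ with $a^n>0$ suffice for the existence of a symplectic form. This fails in dimension four \cite{Taubes}. In higher dimensions it is Conjecture 6.1 of \cite{Eliashberg}. We settle the stable form of the existence problem.

\begin{thm}\label{thm::main}
Let $X$ be a closed connected oriented manifold of dimension $2n\geq 6$. The following are equivalent.
\begin{enumerate}
\item $X$ has a stable complex structure and a class $a\in H^2(X;\Z)$ with $a^n>0$.
\item $X$ is stably diffeomorphic to a symplectic manifold.
\item $X$ is stably diffeomorphic to a symplectic manifold of general type.
\end{enumerate}
If these hold and $\pi_1(X)$ is polycyclic-by-finite, then $X\#s(S^n\times S^n)$ is symplectic for some $s$. If $X$ is simply connected, the form can be taken in any given integral class $a$ with $a^n>0$.
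\end{thm}

This follows from a more precise result, which holds in dimension four as well.

\begin{thm}\label{thm::normal}
Let $X$ be a closed connected stably complex manifold of dimension $2n\geq 4$, and let $a\in H^2(X;\Z)$ satisfy $a^n>0$. There are a closed symplectic manifold $(M,\omega)$ and an $n$-connected degree one normal map $\Pi:M\to X$, normally bordant to the identity, such that
\[
[\omega]=\Pi^*a,\qquad c_1(M)=\Pi^*(c_1(X)-\lambda a).
\]
The integer $\lambda$ can be taken larger than any given number.
\end{thm}

We do not prove Thurston's conjecture itself. The number of summands is not controlled, and the almost complex structure changes so that $c_1$ becomes very negative. In particular the method says nothing about the Calabi-Yau and Fano cases.

The closest earlier results are the following. Gompf realized every finitely presented group as the fundamental group of a closed symplectic manifold \cite{Gompf95}. Fine and Panov showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold of general type \cite{FP}. Eliashberg and Murphy proved an $h$-principle for cobordisms with overtwisted concave boundary, which produces symplectic forms with a conical singularity \cite{EM}. The use of Kreck's surgery in a related problem, that of Stein fillings, is due to Bowden, Crowley and Stipsicz \cite{BCS}.

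In outline, we argue by induction on the dimension. The theorem of Eliashberg and Murphy extends a symplectic form from a hypersurface to the complement of some balls, and we get rid of the balls by taking a fibre product with a degree one map onto $\CP^n$, which we call a tower. This changes the Pontryagin classes, and the main difficulty is to undo the change. We show that every tower has an inverse.

Section \ref{sec::sphere} describes the balls and their boundary. In Section \ref{sec::flags} we define towers and extend symplectic forms from a hypersurface (Proposition \ref{prop::extension}). Fibre products are studied in Section \ref{sec::tame}. In Section \ref{sec::hats} we construct the hypersurfaces along which, in Section \ref{sec::resolution}, the singularities are removed (Proposition \ref{prop::resolution}). Inverses of towers are found in Section \ref{sec::inverse} (Theorem \ref{thm::group}), and the two theorems above are proved in Section \ref{sec::proofs}.

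\section{An overtwisted sphere}\label{sec::sphere}

In this section we describe a contact sphere which is not fillable, but becomes so after a simple modification. Fix $n\geq 2$ and put
\[
G(z,b)=z_1^3+z_2^2+\dots+z_n^2+\chi(|z|)(b_1z_1+b_2).
\]
Here $z\in\C^n$ has $|z|\leq 1$, the parameter $b$ lies in a small ball $\mathcal B\subset\C^2$, and the cutoff $\chi$ equals $1$ near $0$ and vanishes on $[1/2,1]$. Off the discriminant $\mathcal D=\{4b_1^3+27b_2^2=0\}$, the zero sets of $G(\cdot,b)$ form a symplectic bundle, trivial near the boundary of the fibres. The fibre $F$ is the plumbing of two copies of $D^*S^{n-1}$. The group $\pi_1(\mathcal B\setminus\mathcal D)$ is the braid group on three strands, and its generators $\sigma_1,\sigma_2$ act as the Dehn twists in the two zero sections \cite[Section 6]{KS}.

Let $S$ be a compact oriented surface with connected boundary. For a generic $\gamma:(S,\partial S)\to(\mathcal B,\mathcal B\setminus\mathcal D)$, let $E_\gamma$ be the manifold $\{(z,x)\,|\,G(z,\gamma(x))=0\}$ with its corners rounded. The equation gives an isomorphism
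\begin{equation}\label{eq::framing}
TE_\gamma\oplus\C\cong\C^n\oplus TS,
\end{equation}
so a stable complex trivialization of $TS$ frames $E_\gamma$. As $\mathcal B$ is contractible, maps that agree near $\partial S$ give manifolds that are framed bordant relative to the boundary.

Let $\lambda_{\C^n}$ be the radial Liouville form and $\lambda_S$ a Liouville form on $S$. By Thurston's argument \cite{Thurston}, for large $\kappa$ the form $\lambda_{\C^n}+\kappa\lambda_S$ is Liouville near $\partial E_\gamma$, and on all of $E_\gamma$ if $\gamma$ avoids $\mathcal D$. Where defined, its stable complex structure is the one given by \eqref{eq::framing}. The contact structure on the boundary is supported by the open book with page $F$ and monodromy $\gamma|_{\partial S}$.

Choose $\gamma_0:D^2\to\mathcal B$ with boundary $\sigma_1\sigma_2^{-1}$, meeting $\mathcal D$ at two points other than the origin, one for each factor. We take it holomorphic near the first point and antiholomorphic near the second. Put $\Delta=E_{\gamma_0}$ and $Y=\partial\Delta$, let $w:\Delta\to D^2$ be the projection, and fix the contact form
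\[
\alpha=\lambda_{\C^n}+\kappa w^*\lambda_\C
\]
on $Y$, with $\kappa$ large. The two critical points of $w$ cancel the two $(n-1)$-handles of $F$, so $\Delta$ is a ball. The open book of $Y$ is a negative stabilization, hence $Y$ is overtwisted (see \cite[Theorem 1.1]{CMP}, and \cite{HKM} for $n=2$).

The next lemma trades Dehn twists for a commutator, a familiar device in dimension four \cite{EKKOS}.

\begin{lem}\label{lem::filling}
Let $S$ have genus one, and let $\pi:S\to D^2$ collapse a compact subsurface to $0$ and be an orientation preserving diffeomorphism elsewhere. Let $d\beta$ be a positive area form on $S$. For small $\delta>0$, the form $\alpha+\delta\beta$ defines a contact structure on $\partial E_{\gamma_0\pi}$ which has a Liouville filling $Q$. This filling has handles of index at most $n$, and with the framing \eqref{eq::framing} it is bordant to $E_{\gamma_0\pi}$ relative to the boundary.
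\end{lem}
\begin{proof}
We have $\alpha+\delta\beta=\lambda_{\C^n}+\lambda_S$, where $\lambda_S=\kappa\pi^*\lambda_\C+\delta\beta$ is Liouville. The forms $\lambda_{\C^n}+\kappa'\lambda_S$ with $\kappa'\geq1$ are all contact, so they define isotopic structures. Since $\sigma_1$ and $\sigma_2$ are conjugate, $\sigma_1\sigma_2^{-1}$ is a commutator. Hence some $\gamma:S\to\mathcal B\setminus\mathcal D$ agrees with $\gamma_0\pi$ near $\partial S$. Take $Q=E_\gamma$.
\end{proof}

Let $W$ be a compact connected stably complex $2n$-manifold, whose structure is induced along $\partial W$ by a given almost complex structure. The only obstruction to extending the latter, within the given stable class, is an integer $\ob(W)$. It is additive under gluing, and $2\ob(W)$ is the Euler number minus the Chern number $c_n$, both relative to a nowhere zero vector field along $\partial W$ (compare \cite{Thomas}). Connected sum with $S^n\times S^n$, framed as a boundary, adds $(-1)^n$ to it.

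\begin{lem}\label{lem::defect}
One has $\ob(\Delta)=(-1)^n$.
\end{lem}
\begin{proof}
The almost complex structure extends to the complement of the second critical point. Near that point the equation is $\sum z_i^2=\bar w$ in suitable coordinates, so the orientation of $\Delta$ is opposite to that of the coordinates $z$. The gradient of $\operatorname{Re}w$ has index $(-1)^n$. The Chern number of $T^*\Delta$ relative to $dw$ is the obstruction to keeping $dw$ and $\sum z_idz_i$ independent, which is $-1$ because of the orientation. Hence $c_n=-(-1)^n$.
\end{proof}

\section{Flags and towers}\label{sec::flags}

Here we set up the induction. Let $K$ be a closed connected $2N$-manifold with a map to $\CP^N$. Let $L$ be the pull-back of $\mathcal O(1)$, let $a=c_1(L)$, and let $\tilde K$ be the unit circle bundle of $L$. Pull-backs from $K$ are left implicit. \emph{All vanishing statements for the homology or cohomology of spaces over $K$ are meant with coefficients in every local system on $K$.} We write $H_*(K,Z)$ for the relative homology of a map $Z\to K$, and $H_*^\BM$ for Borel-Moore homology.

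Given a virtual complex bundle $\xi$ on $K$, a \emph{$\xi$-manifold} is a manifold $Z$ over $K$ with a stable isomorphism $TZ\cong\xi$ of real bundles. A symplectic form on $Z$ is \emph{compatible} if its stable complex structure is homotopic to the one induced by $\xi$. Denote the bordism groups by $\Omega_*(K,\xi)$. Zero sets of sections of $L$ define $a\cap{}:\Omega_*(K,\xi)\to\Omega_{*-2}(K,\xi-L)$.

We recall some facts on normal invariants \cite{MM,Wall}. A $\xi$-manifold $T\to\CP^n$ of degree one has an invariant $t\in[\CP^n,G/U]$, and every $t$ occurs. The image of $t$ in $[\CP^n,G/O]$ vanishes exactly when $T$ is normally bordant to the identity. Under Whitney sum both sets are finitely generated abelian groups. Sums correspond to transverse fibre products, and pull-backs to transverse pull-backs. Write
\[
\ch(\xi-T\CP^n)=\sum_{j=1}^n\ch_j(t)\,a^j .
\]
Since $G$ has finite homotopy groups, the $\ch_j$ identify $[\CP^n,G/U]\otimes\R$ with $\R^n$, and those with $j$ even are coordinates on $[\CP^n,G/O]\otimes\R$. Let $[k]^*t$ be the pull-back by a self-map of $\CP^n$ which multiplies $a$ by $k$. Then $\ch_j([k]^*t)=k^j\ch_j(t)$.

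For $t\in[\CP^N,G/U]$, fibre product defines an operation $x\mapsto t\cdot x$ on bordism over $K$. It changes $\xi$ by the bundle underlying $t$, and it commutes with $a\cap{}$. In dimension $2n$ it is computed by the restriction of $t$ to $\CP^n$.

\begin{defn}
A \emph{flagged manifold} is a closed $\xi$-manifold $M$ of dimension $2n$, with a compatible symplectic form whose class is a positive multiple of $a$, and with symplectic submanifolds $M=M_n\supset\dots\supset M_0$. Each $M_{j-1}$ is the oriented transverse zero set of a section of $L$ over $M_j$. Let $W_j\subset M_j$ be the complement of an open tubular neighbourhood of $M_{j-1}$, mapped to $\tilde K$ by that section, and let $W_0=M_0$. We require that
\begin{itemize}
\item[(F1)] $H_i(K,M_j)=0$ for $i\leq j$;
\item[(F2)] $\pi_1(W_n)\to\pi_1(\tilde K)$ is an isomorphism, if $n\geq2$.
\end{itemize}
A \emph{singular} flagged manifold is defined in the same way, except that $W_n$ contains finitely many disjoint framed copies of $\Delta$, each mapped to a point of $K$, and the symplectic form is defined only on the complement $M_+$ of their interiors. Each boundary component of $M_+$ is a concave copy of $Y$, along which compatibility is given by \eqref{eq::framing}.

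A \emph{tower} of height $n$, possibly singular, is a flagged manifold of degree one over $K=\CP^n$. Unless we say otherwise, towers are nonsingular.
\end{defn}

For $n\geq2$, killing the meridian in (F2) gives $\pi_1(M)\cong\pi_1(K)$, so $M\to K$ is $n$-connected. Comparing Gysin sequences gives an exact sequence
\[
H_{i-1}(K,M_{j-1})\to H_i(\tilde K,W_j)\to H_i(K,M_j)\to H_{i-2}(K,M_{j-1}).
\]
Thus, granted (F1) for $M_{j-1}$, condition (F1) for $M_j$ is equivalent to
\begin{equation}\label{eq::low}
H_i(\tilde K,W_j)=0\quad\mbox{for }i\leq j.
\end{equation}
For a tower, $\tilde K$ is a sphere, and \eqref{eq::low} says that $W_j$ has no reduced homology below degree $j$. In all cases (F1) and duality give
\begin{equation}\label{eq::high}
H^i(W_j)\cong H_{2j-i}(M_j,M_{j-1})=0\quad\mbox{for }i>j.
\end{equation}

Our first towers are algebraic. Let $q_1,\dots,q_r$ be pairwise coprime with product $P$. Let $\ell_1,\dots,\ell_r,\ell'_1,\dots,\ell'_n$ be linear forms in $y\in\C^{n+1}$, any $n+1$ of them independent. Consider the nonzero solutions of
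\begin{equation}\label{eq::wci}
x_i^{q_i}=\ell_i(y)\quad(1\leq i\leq r),\qquad z_l^P=\ell_l'(y)\quad(1\leq l\leq n),
\end{equation}
and let $\C^*$ act with weights $P/q_i$, $1$, $P$ on $x_i$, $z_l$, $y$. The action is free, since if all $z_l$ vanish then no $x_i$ does. The quotient $T$ is a projective manifold with an ample bundle $L$ of weight one, and $a^n=P^{r-1}/\prod(P/q_i)=1$. Put $T_j=\{z_{j+1}=\dots=z_n=0\}$. Then $T_j\setminus T_{j-1}$ is the Milnor fibre of an isolated complete intersection singularity, so it is $(j-1)$-connected \cite{Hamm}. Finally $TT+\C=\sum L^{P/q_i}+nL-(r-1)L^P$. Therefore $T$ is a tower, and
\begin{equation}\label{eq::chwci}
j!\,\ch_j=\sum_{i=1}^r(P/q_i)^j-1-(r-1)P^j .
\end{equation}
For $r=2$ and $(q_1,q_2)=(2,3)$ the curve $T_1$ has genus one. We call this the \emph{elliptic tower} and denote its invariant by $t_0$. Its restriction to $\CP^j$ is the elliptic tower of height $j$.

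We shall use the following form of \cite[Theorem 1.1]{EM}. Consider a connected almost complex cobordism of dimension $2n\geq4$ between non-empty contact manifolds. Suppose that some negative boundary component is overtwisted and, if $n=2$, that some positive one is too. Then the structure is homotopic, relative to the boundary, to that of a Liouville cobordism.

\begin{prop}\label{prop::extension}
Let $n\geq2$ and $x\in\Omega_{2n}(K,\xi)$. If $a\cap x$ is represented by a flagged manifold $D$, then $x$ is represented by a singular flagged manifold $M$ with $M_{n-1}=D$. Its $n$-th Betti number can be taken arbitrarily large.
\end{prop}
\begin{proof}
Take a representative of $x$ and a bordism from the zero set of a section of $L$ to $D$. Attaching the disc bundle of $L$ over this bordism yields a representative $M$ in which the zero set is $D$. Surgery below the middle dimension \cite[Theorem 1.2]{Wall} in the interior of $W=W_n$ makes $W\to\tilde K$ an $n$-connected map. This gives \eqref{eq::low} and (F2).

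Scale the form of $D$ so that $L$ has a connection form $\theta$ with $d\theta=-\omega_D$, and put $\mu=|u|^2/2$ for $u\in L$. The form $d((\mu-1)\theta)$ extends symplectically over a disc bundle around $D$, whose boundary $R$ is concave.

If $n=2$ we first enlarge this region. Extend $\gamma_0$ to a larger disc, with two more positive intersections with $\mathcal D$, so that the boundary braid becomes $\sigma_1\sigma_2$. The resulting manifold $\Delta'$ is $\Delta$ with two Weinstein handles attached. It is simply connected, its boundary is the standard contact sphere, and it is framed bordant to a ball. Replace $W$ by the boundary connected sum $W\natural\Delta'$. The two handles form a Liouville cobordism from the overtwisted manifold $R\#Y$ to $R$. Add it to the disc bundle, and rename the remainder $W$.

After connected sums with $S^n\times S^n$, as many as we wish, we have $\ob(W)=(-1)^nr$ with $r\geq1$. By Lemma \ref{lem::defect}, the complement of $r$ copies of $\Delta$ in $W$ has zero obstruction. It is therefore a Liouville cobordism. Scale it down and glue it on along a piece of symplectization. The resulting form has a primitive off $D$ which equals $(\mu-1)\theta$ near $D$, so its class is $2\pi a$.
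\end{proof}

\section{Tame maps and fibre products}\label{sec::tame}

We now show that fibre products with towers are symplectic. The method is close to the one Gompf uses for hyperpencils \cite{Gompf04}.

For a complex covector $\beta$ on a symplectic vector space, let $h(\beta)$ be the Poisson bracket of $\operatorname{Re}\beta$ and $\operatorname{Im}\beta$, so that $h(dz)=1$ on $\C$. This is a Hermitian form of signature zero. We call $\beta$ \emph{positive} if $h(\beta)>0$. The maximal positive subspaces are the spaces of $(1,0)$-covectors of tame complex structures. In particular the common kernel of a positive subspace is symplectic.

A smooth map $\Phi$ from a symplectic manifold to $\CP^n$ is \emph{tame} if each tangent space has a tame complex structure for which $d\Phi$ is complex linear. No continuity of these structures is required. Let
\[
C_j=\{z_0=\dots=z_{j-1}=0,\ z_j\neq0\}\subset\CP^n
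\]
be the cell of codimension $j$. We call the point $C_n$ the \emph{vertex}.

\begin{lem}\label{lem::cone}
A flagged manifold, possibly singular, has sections $v_0,\dots,v_n$ of $L$ such that $\Phi=[v_0:\dots:v_n]$ is tame and $M_j=\{v_{j+1}=\dots=v_n=0\}$. Over $C_j$ the map $\Phi$ is a bundle with fibre $W_j$, and the image of $d\Phi$ is $TC_j$. Moreover, for some smooth $\omega$-compatible $J$, the differentials of $v_{j+1},\dots,v_n$ along $M_j$ have type $(1,0)$ for every $j$.
\end{lem}
\begin{proof}
We prove by induction that, in addition, the pointwise complex structures can be chosen tamed by $\omega-c\,\Phi^*\omega_{FS}$ for some constant $c>0$. Let $\Phi_D=[v_0:\dots:v_{n-1}]$ be the map for $D=M_{n-1}$. Give $L|_D$ the pulled back metric and connection, so that $d\theta=-\Phi_D^*\omega_{FS}$. Identify a neighbourhood of $D$ with a disc bundle in $L|_D$ in such a way that
\[
\omega=(\omega_D-\mu\,\Phi_D^*\omega_{FS})+d\mu\wedge\theta,\qquad\mu=|u|^2/2,
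\]
and deform the section $v_n$ defining $D$ so that it equals $u$ there. For small $\varepsilon$, let $\chi$ be a non-increasing function, equal to $1$ near $0$ and positive exactly on $[0,\varepsilon)$. Put
\begin{equation}\label{eq::cone}
\Phi=[\chi(|u|)v_0:\dots:\chi(|u|)v_{n-1}:v_n].
\end{equation}
This sends $W_n=M\setminus\{|u|<\varepsilon\}$ to the vertex. It identifies the open tube with the pull-back of the line bundle $\CP^n\setminus C_n\to\CP^{n-1}$, and it preserves horizontal spaces. On the tube use the complex structures of $D$ horizontally and the pulled back ones vertically. Since $\Phi^*\omega_{FS}=(1-m(\mu))\Phi_D^*\omega_{FS}+m'(\mu)\,d\mu\wedge\theta$ for a smooth function $m$, the additional claim persists with a smaller $c$. Finally take $J=J_D\oplus i$ along $D$.
\end{proof}

We call such a $\Phi$ a \emph{cone map}.

\begin{lem}\label{lem::product}
Let $\tau:T\to\CP^n$ be a cone map of a tower. Let $Z$ be a compact symplectic $2m$-manifold over $K$, and let $\Psi:Z\to\CP^n$ be a map whose restriction to $\partial Z$ is transverse to the cells. Assume that $\Psi^*\eta$ is positive for every nonzero $(1,0)$-covector $\eta$ conormal to a cell. Put $Z'=Z\times_{\CP^n}T$.
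\begin{enumerate}
\item For small $\delta>0$ the form $\omega_Z+\delta\omega_T$ is symplectic on $Z'$, and the isomorphism $TZ'\oplus T\CP^n\cong TZ\oplus TT$ is complex linear for suitable tame structures.
\item If $H_i^\BM(\Psi^{-1}C_j)=0$ for $j\geq1$ and $i<m-j$, then $H_i(Z,Z')=0$ for $i\leq m$.
\item If in addition $m=n\geq2$, then $Z'\to Z$ is an isomorphism on $\pi_1$. The same holds over the complement of any closed submanifold of codimension two transverse to all $\Psi^{-1}C_j$.
\end{enumerate}
\end{lem}
\begin{proof}
For a $(1,0)$-covector $\eta$, the value of $h$ on $\Psi^*\eta-\tau^*\eta$ is $h(\Psi^*\eta)+\delta^{-1}h(\tau^*\eta)$. The second term is non-negative, and it vanishes only if $\eta$ is conormal to the cell. By compactness the sum is positive definite for small $\delta$. Extending this positive subbundle to a maximal one proves the first point.

Over $\Psi^{-1}C_j$ the map $Z'\to Z$ is a product with $W_j$, which has no reduced homology below degree $j$, and $W_0$ is a point. So the $j$-th stratum contributes nothing to $H_i(Z,Z')$ for $i<(m-j)+j+1$. This proves the second point.

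The fibres are compact and connected, so for the third point it suffices to show that every covering of $Z'$ is trivial on each fibre, as it then descends to $Z$. This condition is open in $Z$ and locally constant on each stratum. It holds over the vertex by (F2). For $1\leq j<n$ we have $H_0^\BM(\Psi^{-1}C_j)=0$, so every component of this stratum has a deeper one in its closure, and we conclude by descending induction. Removing a transverse submanifold of codimension two changes neither the components of the strata nor their incidences.
\end{proof}

\begin{defn}
Let $M$ be flagged of dimension $2n$, possibly singular. A tame map $\Phi:M\to\CP^n$ with $\Phi^*\mathcal O(1)\cong L$, constant near each copy of $\Delta$, is \emph{admissible} if $\CP^n$ has an algebraic stratification such that
\begin{itemize}
\item[(A1)] over each stratum $\Phi$ is a bundle, and the image of $d\Phi$ is the tangent space of the stratum;
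\item[(A2)] the fibres over a stratum of codimension $j$ have no cohomology above degree $j$;
\item[(A3)] the preimage of any linear flag transverse to the strata satisfies (F1) and (F2).
\end{itemize}
\end{defn}

Cone maps are admissible. Indeed (A2) is \eqref{eq::high}, and (A3) holds because the linear flags transverse to the cells form a connected set.

Artin's vanishing theorem says that a sheaf on an affine variety, locally constant along an algebraic stratification, has no cohomology above the dimension of its support \cite[Chapter 6]{Schurmann}.

\begin{lem}\label{lem::artin}
Let $\Phi$ satisfy (A1) and (A2), and let $S\subset\CP^n$ be a smooth affine locally closed subvariety of dimension $m$, transverse to the strata. Then $H_i^\BM(\Phi^{-1}S)=0$ for $i<m$.
\end{lem}
\begin{proof}
On $S$ the $j$-th direct image of the coefficient system has support of dimension at most $m-j$. By Artin's theorem and the Leray spectral sequence, $\Phi^{-1}S$ has no cohomology above degree $m$. Now apply Poincar\'e duality.
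\end{proof}

\begin{prop}\label{prop::product}
Let $\Phi:M\to\CP^n$ be admissible and let $T$ be a tower with invariant $t$, both possibly singular. Move the cone map of $T$ by a projective transformation so that its cells are transverse to the strata of $\Phi$. Then $M\times_{\CP^n}T$, with the sum of the two forms, is a possibly singular flagged manifold representing $t\cdot[M]$, and its map to $\CP^n$ is admissible.
\end{prop}
\begin{proof}
The sum of the pointwise complex structures preserves the tangent spaces of the fibre product, which is therefore symplectic and tame over $\CP^n$. Compatibility holds as in Lemma \ref{lem::product}, with $\delta=1$. The new strata are the intersections of the old ones with the cells, and the new fibres are products, whence (A1) and (A2). For (A3), apply the last two points of Lemma \ref{lem::product}, which are purely topological, to the preimage under $\Phi$ of each member of the linear flag. Their hypothesis holds by Lemma \ref{lem::artin}.
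\end{proof}

In particular, the invariants of towers of a given height form a semigroup.

\section{Hypersurfaces with prescribed boundary}\label{sec::hats}

Let $M$ be a singular flagged manifold with a cone map $\Phi$, and put $D=M_{n-1}$. In this section we construct a symplectic hypersurface in $M_+$ which is bounded by the bindings $Y_0=\{w=0\}\subset Y$ and is pulled back from an algebraic cone near $D$. Etnyre and Golla \cite{EG} call such hypersurfaces hats in dimension four. We use Donaldson's peak sections \cite{Donaldson}, transversality along a contact distribution as in \cite{IMP,Giroux}, and a dimension count in the spirit of \cite{Auroux}.

Scale $\omega$ so that $L$ has a connection of curvature $-i\omega$. After attaching a piece of symplectization, each boundary component has a collar $[-\frac12,\frac12]\times Y$ with coordinate $\varphi$, the boundary being $\varphi=-\frac12$. On it $L$ is trivial with connection $d-i\lambda$, where $\lambda$ is a constant multiple of $(1+\varphi)\alpha$. Choose $J$ as in Lemma \ref{lem::cone}, such that $d\varphi+i\lambda$ has type $(1,0)$ on the collars and $dw$ has type $(1,0)$ along $w=0$. Then $e^{-k\varphi}$ is a holomorphic section of $L^k$. We place $Y$ at $\varphi=0$ and put $M^0=M_+\setminus\{\varphi<0\}$. Norms and distances refer to the metric $k\omega(\cdot,J\cdot)$.

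Consider the following pairs $(Z,E)$ of a submanifold and a complex subbundle of $TM|_Z$:
\[
(M^0,TM),\quad(M_j,TM_j)\mbox{ for }j<n,\quad(Y,\ker\alpha),\quad(Y_0,\ker\alpha|_{Y_0}).
\]
Each satisfies $\dim_\R Z\leq2\operatorname{rank}_\C E+1$.

\begin{lem}\label{lem::random}
For every $\varepsilon>0$ there is $\eta>0$ such that, for all large $k$, some section $g$ of $L^k$ has the following properties. It vanishes near $\partial M_+$, its $C^2$ norm is bounded independently of $k$, one has $\|\dbar g\|_{C^1}\leq\varepsilon\eta$, and $|g|+|\partial g|_E|\geq\eta$ on $Z$ for each pair $(Z,E)$.
\end{lem}
\begin{proof}
Fix a large radius $\rho$. Constants $c$ are independent of $\rho$ and of $k$, once $k$ is large. Choose a maximal $\frac12$-separated subset of $M^0$. At each of its points take Darboux coordinates $\zeta$ for $k\omega$, complex linear at that point, and the radial gauge. Consider the sections $e^{-|\zeta|^2/4}$ and $\zeta_le^{-|\zeta|^2/4}$, cut off between the radii $\rho-1$ and $\rho$. Let $g$ be the combination of all these sections with independent coefficients, uniformly distributed in the unit disc. Then
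\[
\|g\|_{C^2}\leq c,\qquad\|\dbar g\|_{C^1}\leq ce^{-\rho^2/8}+o(1)\quad\mbox{as }k\to\infty .
\]

Let $E$ have rank $r$. At a point of $Z$, the $n+1$ coefficients attached to a nearest centre contribute to $(g,\partial g)$ through a linear map with bounded inverse. So $(g,\partial g|_E)\in\C^{r+1}$ has bounded density. The part of $Z$ in a unit ball has an $\eta$-net of at most $c\eta^{-2r-1}$ points, and $|g|+|\partial g|_E|$ is $c$-Lipschitz. Hence this function drops below $\eta$ in the unit ball about a given centre with probability at most $c\eta^{-2r-1}\eta^{2r+2}=c\eta$.

Each such event is independent of the family of all but $c\rho^{2n}$ of the others. The Lov\'asz local lemma \cite[Chapter 5]{AS} says that all can be avoided if the product of these two bounds is at most $1/4$. So $\eta$ can be taken to be a fixed multiple of $\rho^{-2n}$, and it remains to choose $\rho$ large.
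\end{proof}

\begin{lem}\label{lem::donaldson}
For large $k$ there is a section $s$ of $L^k$ over $M_+$, equal to $we^{-k\varphi}$ near the boundary, whose zero set $H$ has the following properties for all $j\leq n$. Along $H\cap M_j$ the covectors $ds,dv_{j+1},\dots,dv_n$ are independent and span a positive subspace, and $H_i(K,H\cap M_j)=0$ for $i\leq j-1$.
\end{lem}
\begin{proof}
Fix a small $\varepsilon$ and put $s=s_0+g$, where $s_0$ is $we^{-k\varphi}$ cut off in the region $\frac14\leq\varphi\leq\frac12$. The errors from the cutoff are exponentially small. Let $m=(k^{1/2}|w|+k^{-1/2})e^{-k\varphi}$ on the collars and $m=0$ elsewhere. We have $\nabla s_0=(dw-2kw\,\partial\varphi)e^{-k\varphi}$. Along $w=0$ the forms $\partial w$ and $\partial\varphi$ are independent and $\dbar w$ vanishes. Therefore $|\partial s_0|$ is comparable to $m$, while
\[
|s_0|+|\dbar s_0|+|\nabla\dbar s_0|\leq ck^{-1/2}m.
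\]
At points where $|\partial s|\leq|\dbar s|$ it follows that $m$ is bounded. Hence there $s_0=o(1)$, and $|\partial s|$, $|\dbar s|$, $|\nabla\dbar s|$ are at most $2\varepsilon\eta$.

We claim that $|s|\geq\eta/2$ at these points when $k$ is large. Otherwise take a sequence of counterexamples with $k\to\infty$, and pass to subsequences as needed. As $m$ is bounded, $\varphi\geq-c\log k/k$, so the distance to $M^0$ tends to zero. If $m\to0$, we contradict Lemma \ref{lem::random} for $M^0$. If $m$ stays away from zero, then $|\varphi|\leq c\log k/k$ and the distance to $Y$ tends to zero. If moreover $k^{-1/2}e^{-k\varphi}\to0$, then $\partial s_0$ tends to zero on $\ker\alpha$, contradicting the lemma for $Y$. In the remaining case $|w|\leq c/k$, so the distance to $Y_0$ tends to zero and $\partial s_0$ tends to zero on $\ker\alpha|_{Y_0}$. This contradicts the lemma for $Y_0$, and the claim follows.

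In particular $|\partial s|>|\dbar s|$ along $H$, that is, $ds$ is positive. Along $H\cap M_j$ with $j<n$ we have $|\partial s|_{TM_j}|\geq\eta>|\dbar s|$. As $dv_{j+1},\dots,dv_n$ have type $(1,0)$ and vanish on $TM_j$, the first property follows.

The function $\psi=-\log|s|$ satisfies
\[
-d(d\psi\circ J)=k\omega+2\operatorname{Im}d(\dbar s/s).
\]
At a critical point $|\partial s|=|\dbar s|$, so by the claim the last term is $O(\varepsilon)$. Thus the Hessian has positive trace on every complex line, and after a small perturbation $\psi$ is Morse with indices at most $n$. It is proper, bounded below, and increasing in $\varphi$ near the boundary. So $M_+\setminus H$ is obtained from $\partial M_+\setminus H$ by attaching cells of dimension at most $n$, and duality gives $H_i(M_+,H)=0$ for $i<n$. The same argument on $M_j$ gives $H_i(M_j,H\cap M_j)=0$ for $i<j$. Now use (F1), which is not affected by the removal of balls.
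\end{proof}

\begin{defn}\label{defn::hat}
Let $\Phi$ be admissible, let $o$ be a point stratum, and put $W=\Phi^{-1}(o)$. A homogeneous polynomial $p$ on $T_o\CP^n$ is a \emph{hat} at $o$ if, for every holomorphic germ $\phi$ at $o$ with leading term $p$, there is a smooth function $\tilde\phi$ near $W$ such that
\begin{enumerate}
\item outside $W$ it is $\phi\circ\Phi$ times a positive function;
\item it equals $w$ near each copy of $\Delta$ in $W$;
\item $d\tilde\phi$ is positive along $H_W=\{\tilde\phi=0\}\cap W\cap M_+$;
\item $H^i(H_W,H_W\cap\partial M_+)=0$ for $i>n-1$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop::hat}
Every singular flagged manifold has a cone map with a hat at the vertex of the form $p=\sum_{l<n}c_lz_l^d$, with all $c_l\neq0$.
\end{prop}
\begin{proof}
Take $s$ as in Lemma \ref{lem::donaldson} and put $d=k+1$ and $p=\sum_{l<n}\varepsilon^{n-1-l}z_l^d$. We also write $p$ for the section $p(v_0,\dots,v_{n-1})$.

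As $\varepsilon\to0$, consider zeros of $p$ in $D$ converging to $x\in M_j\setminus M_{j-1}$. In the trivialization given by $v_j$ we have, in the $C^1$ sense,
\[
p=\sum_{j<l<n}\varepsilon^{n-1-l}v_l^d+\varepsilon^{n-1-j}(1+O(\varepsilon)).
\]
Some term of the sum is at least a constant times $\varepsilon^{n-1-j}$, and $v_l\to0$. Hence the direction of $dp$ subconverges to a nonzero combination of $dv_{j+1},\dots,dv_{n-1}$ at $x$. So we can fix $\varepsilon$ such that, at each point of $D$, the differentials of those among $s,v_n,p$ which vanish there are independent and span a positive subspace.

Now put $s'=sv_n+\varepsilon'p$, so that $ds'=v_n\,ds+s\,dv_n+\varepsilon'dp$. As $\varepsilon'\to0$, consider zeros converging to $x\in H\cup D$. If $x\notin D$ the first term dominates. Let $x\in D$. If $s(x)\neq0$ the first term is negligible. If $p(x)\neq0$ the last one is negligible, since then $|sv_n|$ is comparable to $\varepsilon'$. In all cases the limiting direction of $ds'$ is positive. So $ds'$ is positive along $H'=\{s'=0\}$ for small $\varepsilon'$.

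Next we show that
\begin{equation}\label{eq::hathomology}
H_i(H',Z)=0\quad\mbox{for }i\leq n-2,\qquad\mbox{where }Z=H'\cap D=\{p=0\}\cap D.
\end{equation}
The manifold $B=H\cap D$ has a flag $H\cap M_j$, which satisfies (F1) and is cut out by $v_1,\dots,v_{n-1}$. These sections are homotopic to those of a cone map of $B$ through systems cutting out the flag transversally. The limit argument above shows that, for small $\varepsilon$, the zero set of $p$ in $B$ stays regular along this homotopy, and also while the term in $v_0$ is switched off. So $B\cap Z$ is isotopic to the preimage of a Fermat hypersurface under a cone map. Lemma \ref{lem::artin} gives $H_i^\BM(B\setminus Z)=0$ for $i<n-2$.

In the normal coordinates $(s,v_n)$ of $B$, the hypersurface $H'$ is isotopic to $\{sv_n=-\varepsilon'p|_B\}$. Hence it collapses onto $H\cup D$, with circles as fibres over $B\setminus Z$ and points elsewhere. It follows that $H_i(H\cup D,H')=H_{i-2}^\BM(B\setminus Z)=0$ for $i\leq n-1$. By Mayer-Vietoris $H_i(K,H\cup D)=0$ in the same range, and so $H_i(K,H')=0$ there. Finally $H_i(K,Z)=0$ for $i\leq n-2$, by Lemma \ref{lem::artin} applied to $D\setminus Z$. This proves \eqref{eq::hathomology}.

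Near $D$ replace $s'$ by $\varepsilon'p+\chi_1(|u|)su$, where $\chi_1$ rises from $0$ to $1$ very close to $u=0$ and $|u|\chi_1'$ is small. At a zero in this region the differential is close to a combination of $dp$ and $du$ in which $dp$ has coefficient $\varepsilon'$. So it stays positive, and $H'$ changes by an isotopy. We may thus assume $s'=\varepsilon'p$ near $D$. Choose a new cutoff $\chi$ in \eqref{eq::cone}, supported inside this neighbourhood.

Put $\phi_0=s'/(\varepsilon'v_n^d)$. Near $\partial M_+$ this is $w$ times a nowhere zero function. As $Y$ is simply connected, we may modify that factor in the collars so that $\phi_0=w$ near the boundary, and extend $\phi_0$ by $w$ over the balls. If $\phi$ has leading term $p$, then outside $W$ Taylor's formula gives $\phi\circ\Phi=\chi^d(\phi_0+\chi\phi_1)$, with $\phi_1$ smooth up to $\partial W$. Let $\tilde\phi=\phi_0+\chi\phi_1$, where the second term is extended by zero over $W$. The first three conditions of Definition \ref{defn::hat} are clear, and the last is dual to \eqref{eq::hathomology}.
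\end{proof}

\section{Removing the singularities}\label{sec::resolution}

A hat lets us apply Lemma \ref{lem::filling} by means of the elliptic tower.

\begin{prop}\label{prop::resolution}
Let $M$ be a possibly singular flagged manifold of dimension $2n\geq4$ with an admissible map $\Phi$. Let $O$ be a finite set of point strata whose fibres contain all the copies of $\Delta$. Let $f_0$ be a form of degree $k$ whose leading term at each $o\in O$ is a hat, and whose zero set is elsewhere regular and transverse to the strata. Then $([k]^*t_0)\cdot[M]$ is represented by a nonsingular flagged manifold, which maps to $M$ with degree one.
\end{prop}
\begin{proof}
Choose general forms $f_1,\dots,f_n$ of degree $k$ and put $f=[f_0:\dots:f_n]$. Take as flag of $M$ the preimage of a general linear flag. Near $\Phi^{-1}(o)$ the map $f\circ\Phi$ takes values in the chart $z_1\neq0$. Its coordinate $z_0/z_1$, suitably scaled, is $\phi\circ\Phi$ for a germ $\phi$ as in Definition \ref{defn::hat}. Replace this coordinate by $\tilde\phi$, multiplied by a positive function so that nothing changes outside a small neighbourhood of the fibre and the value near the balls is still $w$. We obtain a map $\Psi$ homotopic to $f\circ\Phi$. Its fibre product $M'$ with the elliptic tower $\tau:T\to\CP^n$ represents $([k]^*t_0)\cdot[M]$.

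We apply Lemma \ref{lem::product} to $M_+$ and to each $M_j$ with $j<n$. The positivity hypothesis follows from the third condition on hats over $O$, and from tameness and transversality elsewhere. The varieties $f^{-1}C_j$ are affine, so Lemma \ref{lem::artin} gives the homological hypothesis, except for the stratum $\Psi^{-1}C_1\cap M_+$. This stratum maps properly to the affine variety $f^{-1}C_1$ of dimension $n-1$, with fibres $H_W$ over $O$. By the fourth condition on hats, the proof of Lemma \ref{lem::artin} applies to its cohomology relative to the boundary, and gives the hypothesis here too. Thus the part $M_+'$ of $M'$ over $M_+$ is symplectic, and it has a flag satisfying (F1) and (F2).

Near a copy of $\Delta$ the map $\Psi$ is $w$, with values in an affine line transverse to $C_1$. The preimage under $\tau$ of the unit disc of this line is a genus one surface $\pi:S\to D^2$ as in Lemma \ref{lem::filling}, and the part of $M'$ over $\Delta$ is $E_{\gamma_0\pi}$. Write $\omega_T=c\,\tau^*\omega_{FS}+d\beta_1$. Let $\beta=c\,\pi^*\beta_0+\beta_1$ on $S$, where $\beta_0$ is a primitive of $\omega_{FS}$ on the line. Then $\lambda+\delta\beta$ is a primitive of the symplectic form near this boundary component of $M'_+$, and it exhibits it as a concave copy of the contact manifold of Lemma \ref{lem::filling}.

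Replace each $E_{\gamma_0\pi}$ by a rescaled copy of $Q$, mapped to a point of $K$. The result $M''$ is a closed manifold with a compatible symplectic form, and it is bordant to $M'$. By the choice of $\beta$, the class of the form of $M'_+$ relative to its boundary primitive is pulled back from $H^2(M_+,\partial M_+;\R)=H^2(M;\R)$, where it is a positive multiple of $a$. As $Q$ is exact, the class of the form of $M''$ is that multiple.

The pair $(Q,\partial Q)$ is $(n-1)$-connected, so (F1) persists. So does (F2), because $\pi_1(\partial Q)$ surjects onto $\pi_1(Q)$ and has trivial image in $\pi_1(\tilde K)$.
\end{proof}

Taking $M=\CP^n$ and $O$ empty, we see that each $[k]^*t_0$ is the invariant of a tower.

\section{Inverses of towers}\label{sec::inverse}

By \eqref{eq::chwci} the elliptic tower has all $\ch_j$ negative. In this section we produce towers which compensate for this in every even degree. The top degree is handled first, by exchanging fillings of a contact manifold.

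\begin{lem}\label{lem::pair}
For even $n\geq2$ there are $(n-1)$-connected Weinstein domains $V,V'$ of dimension $2n$ with trivial complex tangent bundles and $b_n(V)>b_n(V')$, and a contactomorphism $\partial V\cong\partial V'$ under which any stable trivializations of the two bundles differ by a map to $U$ that factors, up to homotopy, through the collapse $\partial V\to S^{2n-1}$.
\end{lem}
\begin{proof}
For $n=2$ take the Milnor fibres of $x^2+y^9+z^{18}$ and $x^3+y^5+z^{15}$, whose Milnor numbers are $136$ and $112$. Each link is the prequantization of a curve of genus four, with a line bundle $\mathcal L$ of degree one. The holomorphic volume form makes $\mathcal L$ a sixth root of the canonical bundle. In both cases $h^0(\mathcal L^3)=2$, with bases $z^3,yz$ and $z^3,y$. In genus at least two, roots of a given even order are classified up to diffeomorphism by the parity of the associated spin structure \cite{GG}. So there is an equivariant diffeomorphism of the links which matches the trivializations of the canonical bundles, and by Gray's theorem it is isotopic to a contactomorphism. The two tangent trivializations then differ by a map to $SU$, which is $2$-connected.

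For $n\geq4$, let $Z$ be a closed $(n-1)$-connected almost parallelizable manifold with nonzero definite intersection form, obtained from $E_8$ plumbings. After replacing $Z$ by $Z\#Z$, its stable tangent bundle is pulled back from a complex bundle on $S^{2n}$. Orient $Z$ so that $c_n>0$. We have $p_{n/2}=\pm2c_n$, and the coefficient of $p_{n/2}$ in the signature formula is at most $1/3$. Hence $b_n(Z)<c_n$, and both numbers are even. Add copies of $S^n\times S^n$ until $b_n(Z)=c_n$.

The connected sum of $Z$ with the standard ball now has $\ob=0$. By Eliashberg's existence theorem \cite{CE} it is a Weinstein domain, with trivial tangent bundle, whose boundary is almost contactomorphic to the standard sphere. Lazarev \cite{Lazarev} proves that, in dimension $2n\geq6$, finitely many Weinstein domains with almost contactomorphic boundaries are almost symplectomorphic to Weinstein domains with contactomorphic boundaries. Apply this to our domain and to the ball. The last condition is automatic, as the boundary is a sphere.
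\end{proof}

Next we embed $V$ in a standard Milnor fibre, by algebraic approximation as in \cite{LM}. A \emph{copy} of $V$ is a symplectic embedding after rescaling the form. The number of disjoint copies that fit in a Liouville domain is invariant under deformation, since the completion is invariant and compact sets can be shrunk by the Liouville flow.

\begin{lem}\label{lem::embedding}
There are integers $e>n$ and $d$ with the following property. Let $\ell_1,\dots,\ell_e$ be linear forms in $y\in\C^n$, any $n$ of them independent. Then the Milnor fibre of the isolated singularity $\{x_i^{q_i}=\ell_i(y),\ 1\leq i\leq e\}$ contains $\prod\lfloor q_i/d\rfloor$ disjoint copies of $V$.
\end{lem}
\begin{proof}
The completion of $V$ is symplectomorphic to a closed complex submanifold of some $\C^e$ \cite{CE}. For large $e$ its normal bundle is trivial, and holomorphically so by the Oka-Grauert principle. By Cartan's Theorem B there are $e-n$ entire functions which vanish on it and have independent differentials along it. Approximate them on a large ball by general polynomials of a common degree $d$. By Moser's argument their zero set contains a copy of $V$.

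Smooth affine complete intersections of this type that are transverse at infinity form a connected family. Eliminating $y$ shows that the Milnor fibre of $\{x_i^d=\ell_i(y)\}$ belongs to this family, so it contains a copy of $V$. In general, deform each $x_i^{q_i}$ to a polynomial with $\lfloor q_i/d\rfloor$ roots of multiplicity $d$. This creates $\prod\lfloor q_i/d\rfloor$ singular points of the previous type, and their Milnor fibres are disjoint in a further smoothing.
\end{proof}

Let $\mathcal C_n\subset[\CP^n,G/O]\otimes\R$ be the convex cone generated by the invariants of towers. The next proof uses covers branched along special arrangements, in the manner of Hirzebruch \cite{Hirzebruch}.

\begin{prop}\label{prop::top}
For even $n$, the closure of $\mathcal C_n$ contains the whole $\ch_n$-axis.
\end{prop}
\begin{proof}
The negative half-axis is obtained from \eqref{eq::chwci} with $r=2$ and $q_1,q_2\to\infty$.

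For the positive one, take forms as in Lemma \ref{lem::embedding} with integer coefficients. Consider all their level sets that meet the grid $\{1,\dots,m\}^n\subset\C^n$. These are $r\leq cm$ hyperplanes, and each grid point lies on exactly $e$ of them. Use them as the first $r$ forms in \eqref{eq::wci}, with pairwise coprime exponents $q_i\geq d$. Let $\ell'_n$ define the hyperplane at infinity and let the other $\ell'_l$ be general.

The affine variety $z_n=1$ covers $\C^n$ with degree $P^n$. Over a grid point it has $P^n/\prod q_i$ singular points as in Lemma \ref{lem::embedding}, the product being over the $e$ hyperplanes through that point. Perturb the arrangement into general position. We get a tower $T$ such that $W_n$ contains at least $m^nP^n(2d)^{-e}$ disjoint copies of $V$.

Replace each copy by $V'$. The embeddings are exact, as $V$ is simply connected, so the symplectic class remains a multiple of $a$. As $V$ and $V'$ are $(n-1)$-connected, so is the new $W_n$. By Lemma \ref{lem::pair} the tangent bundle changes by a bundle supported on the top cell, and such a bundle is pulled back from $\CP^n$ because the degree is one. So we obtain a tower with the same $\ch_j$ for $j<n$. Each replacement lowers the Euler number $c_n$, and so raises $\ch_n$ by $(b_n(V)-b_n(V'))/(n-1)!$. By \eqref{eq::chwci} all the $\ch_j$ of $T$ are $O(mP^n)$, whereas the gain is at least a positive constant times $m^nP^n$. Let $m\to\infty$.
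\end{proof}

It remains to carry the lower degrees from one height to the next. The point is that a single hypersurface of degree $O(m)$ removes the singularities of $m^n$ singular towers at once.

\begin{thm}\label{thm::group}
For $n\geq2$, the images in $[\CP^n,G/O]$ of the invariants of towers form a subgroup.
\end{thm}
\begin{proof}
We show by induction that $\mathcal C_n$ is the whole space. As it is convex, it is enough to show this for its closure. The case $n=2$ is Proposition \ref{prop::top}.

Let $n\geq3$ and let $D$ be a tower of height $n-1$. Since $\pi_{2n-1}(G/U)$ is finite, after replacing $D$ by a fibre power its invariant extends to some $t\in[\CP^n,G/U]$. By Propositions \ref{prop::extension} and \ref{prop::hat}, $t$ is the invariant of a singular tower $T$ whose cone map has a hat, say of degree $d$.

Let $O=\{1,\dots,m\}^n\subset\C^n\subset\CP^n$. For each $o\in O$ take a copy of $T$, moved by a projective transformation which sends the vertex to $o$. The stabilizer of $o$ is transitive on $\CP^n\setminus\{o\}$. So the transformations can be chosen successively in such a way that the cells of positive codimension avoid the rest of $O$ and are transverse to the previous strata. By Proposition \ref{prop::product}, the fibre product of all the copies is a singular tower with invariant $m^nt$ and an admissible map. Over a neighbourhood of $o$ the other factors are diffeomorphisms, and their forms pull back to zero at the points of the fibre over $o$. So the product has a hat of degree $d$ at each $o$.

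Put $k=n(d+1)m$. By Hermite interpolation in each variable, some polynomial of degree at most $k$ has these hats as its leading terms at the points of $O$. We may add to it any multiples, of degree at most $k$, of the polynomials $\prod_{i=1}^m(z_l-i)^{d+1}$ for $1\leq l\leq n$. These have no common zero in $\CP^n\setminus O$. By Bertini's theorem we obtain a form $f_0$ as in Proposition \ref{prop::resolution}. Hence there is a tower with invariant $m^nt+[k]^*t_0$, and
\[
\frac1{m^n}\ch_j(m^nt+[k]^*t_0)=\ch_j(t)+\frac{k^j}{m^n}\ch_j(t_0).
\]
As $m\to\infty$ this converges for every $j\leq n$, and the limit is $\ch_j(t)$ for $j<n$. So the closure of $\mathcal C_n$ projects onto $\mathcal C_{n-1}$, which is the whole space. The projection is an isomorphism for odd $n$. For even $n$ its kernel is the $\ch_n$-axis, and Proposition \ref{prop::top} completes the induction.

Finally let $t$ be the image of a tower. Modulo torsion, $-t$ is a non-negative rational combination of such images. Clearing denominators and torsion gives $bt+t'=0$, with $b\geq1$ and $t'$ the image of a tower. Then $-t=(b-1)t+t'$ is the image of a tower.
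\end{proof}

\section{Stable diffeomorphism}\label{sec::proofs}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm::normal}]
Take $K=X$, with a map to $\CP^n$ classifying $a$, and put $\xi=TX+m(\bar L-L)$. As a real bundle this is $TX$, so the identity defines a class $x\in\Omega_{2n}(X,\xi)$.

Represent $a^{n-1}\cap x$ by a connected surface whose fundamental group surjects onto $\pi_1(X)$. This can be done independently of $m$. Its Chern number is $(c_1(X)-(2m+n-1)a)a^{n-1}$. This is even, and for large $m$ it is at most the Euler characteristic. Adding trivial handles makes the two equal. Stable complex structures on an oriented surface are classified by the Chern number, so the surface is now flagged, with any area form and $a^n$ points.

Apply Propositions \ref{prop::extension}, \ref{prop::hat} and \ref{prop::resolution}, with $f_0=p$, in the dimensions $4,6,\dots,2n$. In dimension $2j$ this gives a flagged manifold representing $a^{n-j}\cap(t\cdot x)$, where $t\in[\CP^n,G/U]$ gains a summand $[k]^*t_0$ at each step. The final $t$ is the invariant of a tower. By Theorem \ref{thm::group}, there is a tower with invariant $t'$ such that $t+t'$ vanishes in $[\CP^n,G/O]$.

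By Proposition \ref{prop::product}, a flagged manifold $M$ represents $(t+t')\cdot x$. The map $\Pi:M\to X$ is then $n$-connected and normally bordant to the identity, and after rescaling $[\omega]=\Pi^*a$. A tower whose curve $T_1$ has genus $g$ has $\ch_1=-2g$. So $c_1(M)$ is as stated, with $\lambda\geq2m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::main}]
Assume the first condition. Replacing the stable complex structure by $TX+m(\bar L-L)$ with $m$ large, we may suppose $(-c_1(X))^n>0$. Theorem \ref{thm::normal} applied to the class $-c_1(X)$ gives a manifold $M$ of general type. Kreck's theorem \cite[Theorem 2]{Kreck} says that closed $2n$-manifolds are stably diffeomorphic if their stable normal maps have $n$-connected lifts to the same fibration over $BSO$ which are bordant. It applies to $\Pi$ and the identity of $X$. Thus the first condition implies the third, and the third implies the second.

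Assume the second condition. Then $X\#s(S^n\times S^n)$ is stably complex for some $s$. As $n\geq3$, the summands do not contribute to $H^2$, so $X$ has a real class with positive top power, hence an integral one. On the punctured sum of the copies of $S^n\times S^n$, the stable complex structure is a map from a wedge of spheres to the $H$-space $SO/U$. Its restriction to the boundary sphere is a sum of Whitehead products, so it is null-homotopic. Hence $X$ is stably complex.

Let $\pi_1(X)$ be polycyclic-by-finite. Crowley and Sixt \cite[Theorem 1.1]{CS} prove that, for all large $s$, a manifold which is stably diffeomorphic to $X\#s(S^n\times S^n)$ and has the same Euler characteristic is diffeomorphic to it. Our $M$ has the same Betti numbers as $X$ outside degree $n$. It maps with degree one to the manifold given by the last use of Proposition \ref{prop::extension}, so $b_n(M)$ can be made arbitrarily large. Hence $M\cong X\#s(S^n\times S^n)$.

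Finally let $X$ be simply connected, and apply Theorem \ref{thm::normal} to the given class $a$. The surgery kernel of $\Pi$ is a nonsingular quadratic form over $\Z$ with vanishing signature or Arf invariant, so it is hyperbolic. Therefore $M\cong X'\#s(S^n\times S^n)$, where $X'\to X$ is a homotopy equivalence with trivial normal invariant. Since $L_{2n+1}(\Z)=0$, this map is homotopic to a diffeomorphism \cite{Wall}. The resulting identification takes $[\omega]$ to $a$.
\end{proof}

\end{document}
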